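\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\ph}{\hat p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Polynomial windows for Ramsey properties of cliques and cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a clique or a cycle and let $r\ge2$. The property that every $r$-colouring of the edges of $G(n,p)$ contains a monochromatic copy of $F$ is known to have a sharp threshold, but the known proofs give no rate. We show that the transition takes place in a window of relative width $n^{-\gamma}$ for some $\gamma>0$. Moreover, if $p$ exceeds the threshold by a factor $1+\eps$, then with probability $1-\exp(-\eps^{O(1)}pn^2)$ the property survives the deletion of any $\eps^{O(1)}pn^2$ edges. Both results hold for all strictly balanced graphs that are bipartite or collapsible.

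The proof does not use Friedgut's criterion. It shows that a colouring of all but a few edges can be repaired after a slight random thinning of the graph.
\end{abstract}
\maketitle

\section{Introduction}

Many classical theorems of extremal combinatorics remain true inside sparse random graphs (see~\cite{Co} for a recent survey). The model case is Ramsey's theorem. We write $G\to(F)_r$ if every colouring of the edges of $G$ with $r$ colours contains a monochromatic copy of $F$. For a graph $F$ containing a cycle, R\"odl and Ruci\'nski~\cite{RR93,RR95} proved that the threshold for $G(n,p)\to(F)_r$ has order $n^{-1/m_2(F)}$, where
\[
m_2(F)=\max\Big\{\frac{e(J)-1}{v(J)-2}\colon J\subseteq F,\ v(J)\ge3\Big\}.
\]

With the order of magnitude settled, one turns to the transition itself. Define $\ph=\ph(n)$ by $\PP(G(n,\ph)\to(F)_r)=1/2$. The threshold is \emph{sharp} if for every fixed $\eps>0$
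\begin{equation}\label{eq:sharp}
\lim_{n\to\infty}\PP(G(n,p)\to(F)_r)=
\begin{cases}
0,&\text{if } p\le(1-\eps)\ph,\\
1,&\text{if } p\ge(1+\eps)\ph.
\end{cases}
\end{equation}
Friedgut, R\"odl, Ruci\'nski, and Tetali~\cite{FRRT} proved this for the triangle and two colours. Schacht and Schulenburg~\cite{SS}, building on~\cite{FHPS}, proved it for two colours and all strictly balanced graphs that become bipartite after the removal of an edge. Friedgut, Kuperwasser, Samotij, and Schacht~\cite{FKSS} then reached any number of colours and a class of graphs that contains all cliques and cycles.

These proofs argue by contradiction from Friedgut's criterion~\cite{Fr}, and they leave two basic questions unanswered. First, \textsl{how wide is the critical window?} They give no explicit function $\eps(n)\to0$ for which~\eqref{eq:sharp} holds. Second, \textsl{how strongly does the property hold just above the window?} For $p=C\ph$ with $C$ large, it is known from~\cite{RR95} that with probability $1-\exp(-\Omega(pn^2))$ every colouring contains $\Omega(pn^2)$ monochromatic copies. For $p=(1+\eps)\ph$ the sharp threshold theorems provide one copy with probability $1-o(1)$.

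For random $k$-SAT a polynomial window was obtained only recently, by Carenini~\cite{Ca} and then by OpenAI~\cite{OA} (see also~\cite{Za} for hypergraph $2$-colouring). In those models the constraints are sampled independently. In our problem the constraints are the copies of $F$, which are determined by the random edges, and we take a different route. Our first result concerns the width of the window.

\begin{theorem}\label{thm:cliques}
Let $F$ be a clique or a cycle on at least three vertices and let $r\ge2$. There is a constant $\gamma>0$ such that~\eqref{eq:sharp} holds with $\eps=n^{-\gamma}$.
\end{theorem}

We prove a stronger statement for a larger class of graphs. A graph $F$ containing a cycle is \emph{strictly balanced} if the maximum in the definition of $m_2(F)$ is attained only by $J=F$. Following~\cite{FKSS}, we call $F$ \emph{collapsible} if for every edge $e$ of $F$ and every endpoint $x$ of $e$ there are an edge $f$ and a homomorphism from $F-f$ to $F-e$ that maps both endpoints of $f$ to $x$. Cliques are collapsible: take $f=e$ and identify its endpoints. A strictly balanced non-bipartite graph $F$ for which some $F-f$ is bipartite is also collapsible: map $F-f$ onto an edge of $F-e$ at $x$. Hence the next theorem covers all graphs treated in~\cite{FRRT,SS,FKSS} by the results quoted above.

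Let $\dist(G)$ be the least number of edges whose removal from $G$ leaves a graph $G'$ with $G'\not\to(F)_r$. Thus $G\to(F)_r$ if and only if $\dist(G)>0$.

\begin{theorem}\label{thm:main}
Let $F$ be a strictly balanced graph that is bipartite or collapsible, and let $r\ge2$. There are constants $\gamma,A>0$ with $\gamma A<1$ such that the following holds.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $p\le(1-n^{-\gamma})\ph$, then $\PP(G(n,p)\to(F)_r)=o(1)$.
\item If $n$ is sufficiently large, $n^{-\gamma}\le\eps\le1/2$, and $p=(1+\eps)\ph$, then
\[
\PP\big(\dist(G(n,p))\le\eps^Apn^2\big)\le\exp\big(-\eps^Apn^2\big).
\]
\end{enumerate}
\end{theorem}

Since $pn^2\ge n$, Theorem~\ref{thm:cliques} follows. Every colouring of a graph $G$ contains at least $\dist(G)/e(F)$ edge-disjoint monochromatic copies of $F$. Part~(ii) therefore extends the strong form of the R\"odl--Ruci\'nski theorem all the way down to the threshold: for fixed $\eps>0$, the first monochromatic copy and a linear number of them are forced within a factor $1+\eps$ of each other.

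The theorem is best possible up to the constants $\gamma$ and $A$. The total variation distance between $G(n,p)$ and $G(n,(1+\eps)p)$ is $O(\eps\sqrt{pn^2})$, so the window has at least polynomial width. Moreover, $G(n,p)$ typically has $O(pn^2)$ edges, and it is empty with probability $\exp(-O(pn^2))$.

From~\cite{FHPS,SS,FKSS} we borrow the idea of playing hypergraph containers~\cite{BMS,ST} against a sprinkling of random edges, and from~\cite{FKSS} the use of collapsibility. Our version of the container lemma adapts an algorithm of Campos and Samotij~\cite{CS}. Friedgut's criterion is replaced by a repair argument. In Section~\ref{sec:tools} we collect the tools and state the two main lemmas, Lemmas~\ref{lem:repair} and~\ref{lem:stuck}. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}, and the two lemmas are proved in Sections~\ref{sec:repair} and~\ref{sec:stuck}. The last section discusses what remains open.

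\section{Main tools and outline of the proof}\label{sec:tools}

We fix $F$ and $r$ as in Theorem~\ref{thm:main} and put
\[
v=v(F),\qquad k=e(F)\ge3,\qquad m=m_2(F)=\frac{k-1}{v-2}>1,\qquad N=n^{2-1/m}.
\]
Graphs are identified with their edge sets, and a \emph{copy} is a copy of $F$ in $K_n$. A graph $G$ is \emph{colourable} if $G\not\to(F)_r$. All constants, including those implicit in asymptotic notation, depend only on $F$ and $r$, and $n$ is sufficiently large. We fix orderings of the edges of $K_n$ and of all other finite sets that occur, so that the word ``first'' is always meaningful. Unless stated otherwise, $\ph/2\le p\le2\ph$.

\subsection{Known results}
We need two facts from the work of R\"odl and Ruci\'nski. The second is~\cite[Theorem~6]{RR93}; see also~\cite{NS}.

\begin{theorem}[\cite{RR93,RR95}]\label{thm:RR}
We have $\ph=\Theta(n^{-1/m})$. Moreover, every graph $H$ with $H\to(F)_2$ has a subgraph $H'$ with $e(H')>m\,v(H')$.
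\end{theorem}

In particular, $pn^2=\Theta(N)$. The following is a special case of Spencer's extension theorem.

\begin{theorem}[{\cite[Theorem~3]{Sp}}]\label{thm:Spencer}
Let $Y$ be a fixed graph with a proper, independent subset of vertices called roots. Suppose that any $u\ge1$ other vertices span, together with the roots, fewer than $mu$ edges. Then asymptotically almost surely (a.a.s.), for every placement of the roots in $[n]$, the number of its extensions to an embedding of $Y$ into $G(n,p)$ is at most twice the expected number.
\end{theorem}

We also use the inequalities of Harris and Janson (see~\cite{JLR}). The latter says that a binomial random set contains no member of a given family with probability at most $\exp(-\mu^2/(2\bar\Delta))$. Here $\mu$ is the expected number of members it contains, and $\bar\Delta$ is the expected number of ordered pairs of intersecting, possibly equal, members it contains.

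Changing one edge changes $\dist$ by at most one. By the Bernstein form of the bounded differences inequality~\cite{Mc}, for $q=O(n^{-1/m})$, $0<y\le1$, and any median $M$ of $\dist(G(n,q))$,
\begin{equation}\label{eq:conc}
\PP\big(|\dist(G(n,q))-M|\ge yN\big)\le2\exp(-\Omega(y^2N)).
\end{equation}

\begin{fact}\label{fact:del}
Let $qn^2\le N$, let $y>0$ be sufficiently small, and let $\cD$ be a family of graphs. The probability that $G(n,q)$ can be turned into a member of $\cD$ by deleting at most $yN$ edges is at most $\exp(\sqrt y\,N)\,\PP(G(n,q)\in\cD)$.
\end{fact}

\begin{proof}
There are at most $\binom n2^i/i!$ ways to add $i$ edges to a graph, and each multiplies its probability by $(q/(1-q))^i$. Now use $\sum_{i\le yN}N^i/i!\le(\mathrm e/y)^{yN}\le\exp(\sqrt y\,N)$.
\end{proof}

\subsection{Trees of copies and typical graphs}
Since $F$ is strictly balanced, it has minimum degree at least two, and there is a constant $\kappa\in(0,1]$ such that
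\begin{equation}\label{eq:gap}
e(J)-1\le m(v(J)-2)-\kappa\qquad\text{for all } J\subsetneq F\text{ with }v(J)\ge3.
\end{equation}
Consequently, for $J\subseteq F$ with at least one edge,
\begin{equation}\label{eq:ext}
n^{v-v(J)}p^{k-e(J)}=
\begin{cases}
O(n^{-\kappa/m}),&\text{if } J\ne F\text{ and }e(J)\ge2,\\
O(1),&\text{in any case.}
\end{cases}
\end{equation}

A copy $F'$ is \emph{pendant} to a graph $H$ at an edge $g\in H$ if $g\in F'$ and $V(F')\cap V(H)=g$. We call $g$ the \emph{parent} of $F'$ and of the $k-1$ edges of $F'-g$, and we call these edges \emph{children}. By~\eqref{eq:gap},
\begin{equation}\label{eq:children}
\parbox{0.85\textwidth}{a set of children in $F'$ that covers at most $u\ge1$ vertices outside $g$ has size at most $mu-\kappa$, unless it consists of all $k-1=m(v-2)$ children.}
\end{equation}
An \emph{$F$-tree} is a graph grown from one edge by repeatedly adding pendant copies.

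\begin{fact}\label{fact:pendant}
Adding a pendant copy $F'$ to a graph creates no copy other than $F'$. Every subgraph $Y$ of an $F$-tree with $v(Y)\ge2$ satisfies $e(Y)-1\le m(v(Y)-2)$, with equality for the tree itself.
\end{fact}

\begin{proof}
A new copy $F''$ contains $u$ vertices of $F'$ outside the parent, where $1\le u\le v-2$. Deleting them leaves a graph $J\subsetneq F''$ with $e(J)\ge k-mu=m(v(J)-2)+1$. By~\eqref{eq:gap} and~\eqref{eq:children}, $J$ is a single edge and $F''$ contains all children of $F'$. Hence $F''=F'$. The second assertion follows from~\eqref{eq:gap} and~\eqref{eq:children} by induction on the number of copies.
\end{proof}

Fix an integer $h\ge4$ with $\kappa\lfloor h/2\rfloor>2m$. A \emph{chain} is an $F$-tree $F_1\cup\dots\cup F_h$ with edges $g_0,\dots,g_h$ such that $F_i$ has parent $g_{i-1}$ and contains $g_i$ as a child, and $g_{i-1}\cap g_{i+1}=\emptyset$ for $0<i<h$. Its other edges are called \emph{supporting}. The \emph{excess} of a graph $H$ is $e(H)-m\,v(H)$. Put $D=\lceil2m/\kappa\rceil$ and let $A_0$ be a large constant.

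\begin{definition}\label{def:typical}
A graph $G\subseteq K_n$ is \emph{typical} if it has the following properties.
\begin{enumerate}[label=\upshape(G\arabic*)]
\item\label{G1} $e(G)\le A_0N$.
\item\label{G2} For distinct edges $g,f$ of $F$, every placement of $g$ extends to at most $A_0/p$ embeddings of $F$ into $K_n$ that map $F-g-f$ into $G$.
\item\label{G3} For every chain, every placement of $g_0$ and $g_h$ extends to at most $A_0n^{-2}p^{-h}$ embeddings into $K_n$ that map all supporting edges into $G$.
\item\label{G4} No subgraph of $G$ with at most $(\log n)/A_0$ vertices and treewidth at most $v(D+2)$ has positive excess.
\end{enumerate}
\end{definition}

Subgraphs of typical graphs are typical. In Section~\ref{sec:typical} we check that $G(n,p)$ is a.a.s.\ typical.

\subsection{Gadgets}\label{sec:gadgets}
Let $A_1\ge1$ be a constant that bounds the expected number of copies through a given pair whose other edges lie in $G(n,p)$. Fix an integer $\Delta$ with
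\begin{equation}\label{eq:Delta}
(h+1)(kA_1)^h\frac{A_1^{\Delta+1}}{(\Delta+1)!}\le\frac1{2A_1}.
\end{equation}

\begin{definition}\label{def:gadget}
A \emph{gadget} at a pair $g$ is an $F$-tree in $K_n$, grown from $g$ and labelled as follows. The edge $g$ is \emph{designated} and has depth $0$. To every designated edge of depth $i\le h$ at most $\Delta$ pendant copies are attached. If $i<h$, then in each of them one child is designated and has depth $i+1$, and the other children are \emph{supporting}. A designated edge of depth at least two must be disjoint from its grandparent. Designated edges of depth $h$ are \emph{centres}, and all their children are \emph{leaves}.
\end{definition}

The copies on the way from $g$ to a centre form a chain. The disjointness requirement can always be met, because the grandparent has at most one vertex in the copy, this vertex lies in the parent, and $F$ is not a star. Let $L$ be the maximum number of edges of a gadget.

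The \emph{body} of a gadget consists of its leaves and its designated edges other than $g$. Its \emph{weight} is $p^{|\text{body}|}$. It is \emph{supported} by $H$ if all its supporting edges lie in $H$.

Put $\Gamma=E(K_n)\times[r]$. We regard an assignment of colours to the leaves as a subset of $\Gamma$. It \emph{blocks} colour $i$ at a centre if in some copy attached to that centre all leaves have colour $i$. It is \emph{good} if at least two colours remain unblocked at every centre.

\subsection{Main probabilistic lemmas}
From now on $a$ is a sufficiently large constant, and $\eta$ is a parameter with
\begin{equation}\label{eq:eta}
n^{-1/a^2}\le\eta\le\eta_0,
\end{equation}
where $\eta_0>0$ is a small constant chosen after all other constants. Error terms $o(1)$ are uniform in $p$ and $\eta$. We put
\[
\varrho=\exp(-\eta^{-a})\qquad\text{and}\qquad\beta=\eta^{-a-2},
\]
and $S$ denotes a random graph $G(n,\eta p)$ that is independent of everything else.

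A \emph{partial colouring} $\sigma$ of a graph $H$ colours some of its edges without creating a monochromatic copy. The uncoloured edges of $H$ are its \emph{holes}. Let
\[
U(\sigma)=\{(f,i)\in\Gamma\colon\text{there is no copy }F'\ni f\text{ with }F'-f\subseteq\sigma^{-1}(i)\}.
\]
For $U\subseteq\Gamma$, a graph is \emph{$U$-colourable} if all its edges can be coloured, without a monochromatic copy, so that every edge $f$ receives a colour $i$ with $(f,i)\in U$.

Given costs $\omega\colon H\to[0,\infty]$, let $\omega(\sigma)$ be the total cost of the holes of $\sigma$. For $T\subseteq\Gamma$ define
\begin{align*}
w_{H,\omega,T}(S)&=\max\big\{\exp(-\omega(\sigma))\colon T\subseteq U(\sigma)\text{ and $S$ is $U(\sigma)$-colourable}\big\},\\
Z(H,\omega,T)&=\EE\,w_{H,\omega,T}(S).
\end{align*}
The maximum is over the partial colourings of $H$, and $\max\emptyset=0$. Note that $w_{H,\omega,T}$ is a decreasing function of $S$ with values in $[0,1]$. Informally, $Z(H,\omega,\emptyset)$ is not too small if $H$ has partial colourings with few holes that can accommodate the sprinkled edges. The first lemma says that in this case almost all holes can be removed by a slight thinning. In it, $\beta$ stands for the constant cost function.

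\begin{lemma}\label{lem:repair}
There is a constant $c\in(0,1)$ with the following property. Let $G=G(n,p)$ and $W=G(n,\eta^c)$ be independent. Then with probability at least $1-\eta-o(1)$,
\[
Z(G,\beta,\emptyset)\ge\exp(-\eta^aN/4)\quad\text{implies}\quad\dist(G\setminus W)\le\eta^{3a^2}N.
\]
\end{lemma}

Its proof relies on the second lemma. We call a gadget \emph{stuck} for $(H,\omega,T)$ if
\[
Z(H,\omega,T\cup E)<\varrho\,Z(H,\omega,T)
\]
for every good assignment $E$ of its leaves.

\begin{lemma}\label{lem:stuck}
Let $H$ be typical and suppose that $Z(H,\omega,T)\ge\exp(-\eta^aN)$. Then for every pair $g$, the gadgets at $g$ that are supported by $H$ and stuck for $(H,\omega,T)$ have total weight at most $\eta^2$.
\end{lemma}

The idea behind Lemma~\ref{lem:repair} is as follows. A hole can be filled if we recolour one further edge in every copy through it, then one further edge in every copy through those, and so on. This produces a tree, which we stop at gadgets. Lemma~\ref{lem:stuck} holds for every pair $g$ and every set $T$ of earlier demands. It therefore shows that, with overwhelming probability, all but a bounded number of the gadgets can be completed simultaneously. So the hole is exchanged for a bounded number of holes far down the tree. Since every copy offers $k-1\ge2$ ways to continue, there are polynomially many (in $1/\eta$) trees with disjoint sets of new holes, and one of these sets is deleted by the thinning. The quantity $Z$ allows us to treat all holes at once while examining only one of them at a time.

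\section{Proof of the main theorem}\label{sec:main}

We first turn Lemma~\ref{lem:repair} into a statement about $\dist$ alone. We then iterate it, squaring $\eta$ in each round, until no hole is left.

\begin{claim}\label{cl:step}
If $\PP\big(\dist(G(n,(1+\eta)p))\le\eta^{4a}N\big)\ge1/2$, then
\[
\PP\big(\dist(G(n,(1-\eta^c)p))\le\eta^{3a^2}N\big)\ge1-\eta-o(1).
\]
\end{claim}

\begin{proof}
Let $G=G(n,p)$ and $y=2\eta^{4a}$. The random graph $G\cup S$ has edge probability at most $(1+\eta)p$. By~\eqref{eq:conc} and~\eqref{eq:eta}, a.a.s.\ $\dist(G\cup S)\le yN$. Hence $G$ is a.a.s.\ such that this inequality holds with probability at least $1/2$ over $S$. Fix such a graph $G$.

Suppose that $\varphi$ is a partial colouring of $G\cup S$ with at most $yN$ holes, and let $\sigma$ be its restriction to $G$. After deleting the holes from $S$ we are left with a $U(\sigma)$-colourable graph $S'$, so $w_{G,\beta,\emptyset}(S')\ge\exp(-\beta yN)$. Fact~\ref{fact:del} now gives
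\[
Z(G,\beta,\emptyset)\ge\tfrac12\exp\big(-\sqrt y\,N-\beta yN\big)\ge\exp(-\eta^aN/4).
\]
Since $G\setminus W$ is distributed as $G(n,(1-\eta^c)p)$, the claim follows from Lemma~\ref{lem:repair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We show that for $\ph\le q\le2\ph$ and $\eta$ as in~\eqref{eq:eta},
\begin{equation}\label{eq:iter}
\PP\big(\dist(G(n,q))\le\eta^{4a}N\big)\ge\tfrac12\quad\Longrightarrow\quad G(n,(1-6\eta^c)q)\text{ is a.a.s.\ colourable.}
\end{equation}
Put $\eta_1=\eta$ and $q_1=q$, and define
\[
\eta_{i+1}=\max\{\eta_i^2,n^{-1/a^2}\}\qquad\text{and}\qquad q_{i+1}=\frac{1-\eta_i^c}{1+\eta_i}\,q_i.
\]
Let $t$ be the first index with $\eta_t=n^{-1/a^2}$. Then $q_{t+1}\ge(1-2\sum_{i\le t}\eta_i^c)q\ge(1-6\eta^c)q\ge\ph/2$. Since $\eta_i^{3a^2}\le\eta_{i+1}^{4a}$, we may apply Claim~\ref{cl:step} with $\eta_i$ and $p=q_i/(1+\eta_i)$ for $i=1,\dots,t$ in turn. The last application shows that a.a.s.\ $\dist(G(n,q_{t+1}))\le N/n^3<1$. This proves~\eqref{eq:iter}.

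Let $\gamma<c/a^2$. Part~(i) follows from~\eqref{eq:iter} with $q=\ph$ and $\eta=n^{-1/a^2}$, because $\dist(G(n,\ph))=0$ with probability $1/2$.

For part~(ii) take $q=(1+\eps)\ph$ and $\eta=\min\{\eta_0,(\eps/12)^{1/c}\}$, which satisfies~\eqref{eq:eta}. Then $(1-6\eta^c)q\ge\ph$, so the conclusion of~\eqref{eq:iter} is false. Hence the median of $\dist(G(n,q))$ exceeds $\eta^{4a}N$, and~\eqref{eq:conc} yields
\[
\PP\big(\dist(G(n,q))\le\eta^{4a}N/2\big)\le2\exp\big(-\Omega(\eta^{8a}N)\big).
\]
As $\eta\ge\eps^{O(1)}$, $\eps\le1/2$, and $\eta^{8a}N\to\infty$, this gives~(ii) for a large constant $A$. Finally, we decrease $\gamma$ so that $\gamma A<1$.
\end{proof}

\section{Proof of Lemma~\ref{lem:repair}}\label{sec:repair}

We begin with the local structure of $G(n,p)$. In Section~\ref{sec:oneball} we show how to recolour the neighbourhood of one edge, and in Section~\ref{sec:finish} we deduce the lemma.

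\subsection{Some typical properties of $G(n,p)$}\label{sec:typical}

\begin{lemma}\label{lem:typical}
If $A_0$ is large enough, then $G(n,p)$ is a.a.s.\ typical.
\end{lemma}

\begin{proof}
Property~\ref{G1} follows from Chernoff's inequality. Property~\ref{G2} follows from~\eqref{eq:children} and Theorem~\ref{thm:Spencer}, the expected number of embeddings being $O(n^{v-2}p^{k-2})=O(1/p)$.

For~\ref{G3} we apply Theorem~\ref{thm:Spencer} to the supporting edges of the chain, rooted at the four vertices of $g_0\cup g_h$. The roots are independent since $h\ge4$, and the expected number of extensions is $O(n^{h(v-2)-2}p^{h(k-2)})=O(n^{-2}p^{-h})$. Let $V$ consist of the roots and $u\ge1$ other vertices, and let $u_i$ be the number of vertices of $V$ in $F_i$ but not in $g_{i-1}$. By~\eqref{eq:children}, $V$ spans at most $mu_i-\kappa$ supporting edges of $F_i$ if $u_i\ge1$, and none otherwise.

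Suppose that $V$ meets every $g_i$. Then $u_i+u_{i+1}\ge1$ for all $i<h$, because $g_{i-1}\cap g_{i+1}=\emptyset$. So $V$ spans at most $m(u+2)-\kappa\lfloor h/2\rfloor<mu$ supporting edges. Now suppose that $V$ misses some $g_i$. Then we apply the same bound to $F_1,\dots,F_i$ starting from $g_0$, and to $F_h,\dots,F_{i+1}$ starting from $g_h$, and obtain at most $mu-\kappa$ supporting edges. This verifies the hypothesis of Theorem~\ref{thm:Spencer}.

For~\ref{G4}, recall that there are $\exp(O(t))$ unlabelled graphs with $t$ vertices and bounded treewidth, and that each has $O(t)$ edges. A positive excess is at least $1/(v-2)$. Hence the expected number of such subgraphs with positive excess is at most $\exp(O(t))\,n^{-1/(k-1)}$. The sum over $t\le(\log n)/A_0$ is $o(1)$.
\end{proof}

For an edge $z$ of $G$ we define \emph{balls} $B_0\subseteq B_1\subseteq\dots$ as follows. Let $B_0=\{z\}$, and let $B_j$ be the union of $B_{j-1}$ and all copies in $G$ that share an edge with $B_{j-1}$. The \emph{level} of an edge is the least $j$ such that it lies in $B_j$. The level of a copy in $G$ is the least $j$ such that it shares an edge with $B_{j-1}$. Level $j$ is \emph{regular} if all copies of level $j$ are pendant to $B_{j-1}$ and no two of them share a vertex outside $V(B_{j-1})$.

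We build the balls level by level. At each level we go through the copies in order and add those that are not yet contained in the current graph. Each addition is a \emph{step}, and a step that is not pendant to the current graph is \emph{degenerate}. Growth sequences of this kind go back to~\cite{RR93,NS}. Pendant steps preserve the excess, and by~\eqref{eq:gap} degenerate steps increase it by at least $\kappa$.

\begin{lemma}\label{lem:balls}
There is a constant $c_0>0$ such that the following holds if $G$ is typical, $z\in G$, and $j\le c_0\log n$. The construction of $B_j$ has at most $D$ degenerate steps, at most $2D$ of the levels $1,\dots,j$ are not regular, and $B_j$ is colourable.
\end{lemma}

\begin{proof}
Mark the first $D+1$ degenerate steps, or all of them if there are fewer. Then repeatedly mark every step that introduced a vertex or an edge of a marked step. A degenerate step directly causes at most $v+k$ marks. For a pendant step it suffices to follow the step that introduced its parent, which has a lower level. So $O(j)$ steps are marked.

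Let $H_0$ be the union of $z$ and the marked steps. Within $H_0$ every marked step meets the earlier ones exactly as it did before. Placing the vertices of the degenerate steps in every bag, and using one bag for each pendant step, we see that $H_0$ has treewidth at most $v(D+2)$. If $c_0$ is small, then by~\ref{G4} no subgraph of $H_0$ has positive excess. As $1-2m+(D+1)\kappa>0$, there are at most $D$ degenerate steps.

By Theorem~\ref{thm:RR}, $H_0$ is colourable. The unmarked steps can be added to $H_0$ in their original order, and each is pendant when it is added. By Fact~\ref{fact:pendant} the colouring extends over them, so $B_j$ is colourable.

Finally, suppose that levels $i-1$ and $i$ contain no degenerate step. A copy of level $i$ has no edge in $B_{i-2}$, so it is completed by a step of level $i-1$ or $i$. By Fact~\ref{fact:pendant} it equals that step. Hence all copies of level $i$ are pendant steps, and level $i$ is regular.
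\end{proof}

We now fix the remaining parameters. Put
\[
K=3a^2,\qquad x=(K+3)L,\qquad I=2x(x+1)+1.
\]
For a small constant $c_1>0$, chosen below, put
\[
R=\lceil c_1\log(1/\eta)\rceil,\qquad j^*=3R(I+2D),\qquad c=\frac{c_1}{3x}.
\]
We may assume that $j^*\le c_0\log n$ and $R\ge h+2$. For $j\in\{0,3R,\dots,j^*-3R\}$, we call $B_{j+3R}\setminus B_j$ an \emph{annulus} with \emph{inner ball} $B_j$ if the levels $j+1,\dots,j+3R$ are all regular. If $G$ is typical, then there are at least $I$ annuli.

An annulus has the structure of a forest. Each of its copies has a parent at the preceding level. Each of its edges of level $i<j+3R$ lies in exactly one copy of level $i$, and otherwise only in its \emph{child copies}, the copies of which it is the parent. So we may speak of ancestors and descendants.

Consider an edge $g$ whose level lies between $j+R$ and $j+2R$. It is \emph{light} if $g$ and each of its descendants at most $h$ levels below it have at most $\Delta$ child copies. It is \emph{resolvable} if it is light, or if its level is less than $j+2R$ and each of its child copies contains a resolvable child. We call $z$ \emph{tame} if $|B_{j^*}|\le1/\eta$ and, in every annulus, all edges of level $j+R$ are resolvable.

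\begin{lemma}\label{lem:tame}
If $c_1$ is small enough, then for $G=G(n,p)$ and every pair $z$,
\[
\PP(\text{$G$ is typical and $z$ is not tame}\mid z\in G)\le\eta^{K+2}.
\]
\end{lemma}

\begin{proof}
The event $B_i=B$ is the intersection of the event $B\subseteq G$ with a decreasing event. By Harris's inequality, conditioning on it does not raise the probability of an increasing event that depends on the pairs outside $B$.

The pendant steps of level $i+1$ have disjoint sets of children. So, given $B_i$, there are at least $y$ of them with probability at most $(A_1|B_i|)^y/y!$. For $y=\lceil6A_1|B_i|+\log^2(1/\eta)\rceil$ this is at most $2^{-y}$. A typical graph has at most $D$ further steps. Hence, apart from an event of probability $\eta^{K+3}$, a typical $G$ satisfies $|B_{i+1}|\le A_2(|B_i|+\log^2(1/\eta))$ for all $i<j^*$, where the constant $A_2\ge1$ does not depend on $c_1$. If $c_1$ is small, this gives $|B_{j^*}|\le(2A_2)^{j^*}\log^2(1/\eta)\le1/\eta$.

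Now let $g$ be an unresolvable edge of level $j+R$ in an annulus. It has a child copy without resolvable children, and the same holds for each of these children, down to level $j+2R$. We obtain an $F$-tree with at most $(k-1)^R$ copies that ends in $(k-1)^R$ edges, none of which is light. Below each of these edges there is a path of at most $h$ copies followed by $\Delta+1$ copies at a single edge. All these copies together form an $F$-tree that meets $B_{j+R}$ only in $g$. By~\eqref{eq:Delta}, the expected number of such trees at $g$ is at most
\[
A_1^{(k-1)^R}(2A_1)^{-(k-1)^R}\le2^{-2^R}.
\]
A union bound over $j$, and over at most $1/\eta$ edges $g$ for each $j$, completes the proof.
\end{proof}

\subsection{Recolouring a ball}\label{sec:oneball}
Define costs by $\omega(f)=\beta/(2x)$ for $f\in W$ and $\omega(f)=\beta$ otherwise. Let $G$ be typical, let $z$ be tame, and fix an annulus with inner ball $B_j$.

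We first place gadgets in the annulus. All edges of level $j+R$ are \emph{picked}. A picked edge that is light is called a \emph{root}. For a picked edge that is not light, we pick the first resolvable child in each of its child copies. This process ends by level $j+2R$. At each root we grow a gadget. It uses all child copies of its designated edges, and in each of them we designate the first child allowed by Definition~\ref{def:gadget}. No root is a descendant of another, so the bodies of these gadgets are disjoint. Let $P$ be their union. It depends only on $G$, $z$, and $j$.

A \emph{seed} $s$ assigns to every copy $F'$ in $K_n$ and every $g\in F'$ an edge $s(F',g)\in F'-g$. All edges of level $j$ are \emph{selected}. If $g$ is selected, has level less than $j+R$, and has a child copy $F'$, then $s(F',g)$ is selected. The picked edges and the gadgets that descend from a selected edge of level $j+R$ are selected as well. Let $H$ be obtained from $G$ by removing $B_j$, the selected edges, and the bodies of the selected gadgets. Every selected gadget is supported by $H$.

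We use two cost functions on $H$. The function $\omega_0$ is the restriction of $\omega$. The function $\omega_1$ equals $\infty$ on $P\cap H$ and agrees with $\omega$ elsewhere.

For $\omega'\in\{\omega_0,\omega_1\}$ we define a set $X=X(s,\omega')\subseteq P$. If $Z(H,\omega',\emptyset)<\exp(-\eta^aN/2)$, then $X=\emptyset$. Otherwise we start with $T=\emptyset$ and go through the selected gadgets in the order of their roots. If the current gadget is stuck for $(H,\omega',T)$, we \emph{skip} it. If not, we add to $T$ the first good assignment $E$ of its leaves with $Z(H,\omega',T\cup E)\ge\varrho Z(H,\omega',T)$. Let $X$ be the union of the bodies of the skipped gadgets. There are at most $1/\eta$ gadgets, so throughout this process
\begin{equation}\label{eq:process}
Z(H,\omega',T)\ge\exp(-\eta^{-a-1})\,Z(H,\omega',\emptyset)\ge\exp(-\eta^aN).
\end{equation}
The seed \emph{fails} for $\omega'$ if at least $K+3$ gadgets are skipped. Otherwise it \emph{succeeds}, and then $|X|\le x$.

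\begin{lemma}\label{lem:extend}
If $Z(G,\omega,\emptyset)\ge\exp(-\eta^aN/4)$, then
\[
Z(H,\omega',\emptyset)\le\exp\big(\beta/4+\omega(X)\big)\,Z(G,\omega,\emptyset),
\]
where $\omega(X)$ is the total cost of the edges in $X$.
\end{lemma}

\begin{proof}
This is trivial if $Z(H,\omega',\emptyset)<\exp(-\eta^aN/2)$. Otherwise let $T$ be the final set of the process, and let $\sigma$ be a partial colouring of $H$ with $T\subseteq U(\sigma)$. We extend $\sigma$ to $G\setminus X$. Colour $B_j$ using Lemma~\ref{lem:balls}, and colour the leaves of the gadgets that were not skipped according to $T$. Then, from the top down, give every remaining removed edge outside $X$ a colour different from that of its parent. At a centre choose an unblocked colour, which is possible because the assignments are good.

The extension $\sigma'$ is a partial colouring of $G$. Indeed, a copy that contains a removed edge either lies in $B_j$ or is a child copy of a removed edge $g$. If $g\in X$, then the copy contains a hole. If $g$ is a coloured leaf, then its children lie in $H$, and the copy is not monochromatic because $T\subseteq U(\sigma)$. If $g$ is a coloured centre, then its colour is unblocked. In all other cases the copy has a child that is a hole or is coloured differently from $g$. Moreover, $\omega(\sigma')\le\omega'(\sigma)+\omega(X)$.

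Call a pair $f$ \emph{close} if there is a copy $F'\ni f$ such that $F'-f$ lies in $G$ and contains a removed edge. By~\ref{G2} there are $O(1/(\eta p))$ close pairs, so $S$ avoids them with probability $\Omega(1)$. The sets $U(\sigma)$ and $U(\sigma')$ agree on all other pairs. Hence, if $S$ avoids the close pairs, then $w_{G,\omega,\emptyset}(S)\ge\exp(-\omega(X))\,w_{H,\omega',T}(S)$. Since $w_{H,\omega',T}$ is decreasing, Harris's inequality gives
\[
Z(G,\omega,\emptyset)\ge\Omega(1)\cdot\exp(-\omega(X))\,Z(H,\omega',T).
\]
The lemma follows from~\eqref{eq:process} and the choice of $\beta$.
\end{proof}

\begin{lemma}\label{lem:encode}
Fix $z$, $W$, $j$, a seed $s$, and $i\in\{0,1\}$. The probability that $G=G(n,p)$ is typical, $z$ is a tame edge of $G$, the set $B_{j+3R}\setminus B_j$ is an annulus, and $s$ fails for $\omega_i$ is at most $p(2\eta)^{K+3}$.
\end{lemma}

\begin{proof}
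Let $G$ be such a graph. Let $Q_1,\dots,Q_{K+3}$ be the first skipped gadgets, let $g_1,\dots,g_{K+3}$ be their roots, and let $T_1,\dots,T_{K+3}$ be the values of $T$ when they were skipped. Let $G'$ be obtained from $G$ by deleting their bodies. We claim that $G'$ and the roots $g_t$ determine $H$, $\omega_i$, and all $T_t$.

Deleting the bodies destroys every child copy of each $g_t$. By the forest structure of the annulus, the ball of radius $j+3R$ around $z$ in $G'$ is $B_{j+3R}$ without the descendants of the $g_t$. In particular, we know $B_j$, the selected edges up to level $j+R$, and the ancestors of the $g_t$.

Next we reconstruct the picked edges. The ancestors of the $g_t$ at levels $j+R$ and beyond were picked and were not light. In a child copy that contains some $g_t$ or one of its ancestors as a child, that edge was the one picked. Every other decision concerns edges that have the same descendants in $G'$ as in $G$, and so it can be read off from $G'$. Thus we recover all picked edges and all gadgets other than the $Q_t$, and with them $H$ and $\omega_i$. Skipped gadgets do not contribute to $T$. We can therefore rerun the process, skipping the roots $g_t$, and recover the sets $T_t$. This proves the claim.

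Given $G'$, there are at most $\eta^{-(K+3)}$ choices for the roots, since they lie in a ball with at most $1/\eta$ edges. Given the roots, $Q_t$ is a gadget at $g_t$ that is supported by $H$ and stuck for $(H,\omega_i,T_t)$. By~\eqref{eq:process} and Lemma~\ref{lem:stuck}, the choices for $Q_t$ have total weight at most $\eta^2$. The graph $G$ is determined by $G'$ and the $Q_t$, and its probability is that of $G'$ multiplied by at most twice the weight of each $Q_t$. Summing over all $G'$ that contain $z$, we obtain the bound $p\,\eta^{-(K+3)}(2\eta^2)^{K+3}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:repair}}\label{sec:finish}
Call an edge $z$ of a typical graph $G$ \emph{repairable} if it is tame and, for every annulus, some seed succeeds for $\omega_0$ and some seed $s$ succeeds for $\omega_1$ with $X(s,\omega_1)\subseteq W$. We first show that for every pair $z$
\begin{equation}\label{eq:repairable}
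\PP(\text{$G$ is typical, $z\in G$, and $z$ is not repairable})=O(p\,\eta^{K+2}).
\end{equation}

By Lemmas~\ref{lem:tame} and~\ref{lem:encode} and Markov's inequality, we may assume that $z$ is tame and that, for every annulus and both cost functions, at least half of all seeds succeed. Fix an annulus. An edge of $P$ can lie in $X(s,\omega_1)$ only if its ancestor at level $j+R$ is selected, and this happens for a proportion $(k-1)^{-R}\le2^{-R}$ of the seeds. Hence any set of at most $2^R/4$ edges is avoided by $X(s,\omega_1)$ for some successful seed $s$. We can therefore greedily find $\lfloor2^R/(4x)\rfloor$ successful seeds whose sets $X(s,\omega_1)$ are pairwise disjoint.

By the definition of $\omega_1$, the success of these seeds and their sets depend only on $G$ and $W\setminus P$. Given these, the sets are contained in $W$ independently, each with probability at least $\eta^{cx}\ge2^{-R/2}$. The probability that none of them is contained in $W$ is at most $\exp(-2^{R/2}/(8x))\le\eta^{K+2}$. There are $O(1)$ annuli, so~\eqref{eq:repairable} follows.

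By~\eqref{eq:repairable}, Lemma~\ref{lem:typical}, and Markov's inequality, with probability at least $1-\eta-o(1)$ the graph $G$ is typical and all but at most $\eta^KN/2$ of its edges are repairable. Fix such $G$ and $W$, and suppose that $Z(G,\beta,\emptyset)\ge\exp(-\eta^aN/4)$. Since $\omega\le\beta$, the same lower bound holds for $Z=Z(G,\omega,\emptyset)$.

Let $\mu$ be the distribution of $S$ reweighted by the factor $w_{G,\omega,\emptyset}(S)/Z$. For each $S$ in its support, let $\sigma_S$ be a partial colouring that attains the maximum in $w_{G,\omega,\emptyset}(S)$. We claim that every repairable edge $z\notin W$ satisfies
\begin{equation}\label{eq:hole}
\mu(z\text{ is a hole of }\sigma_S)\le I\exp(-\beta/4).
\end{equation}
Choose $I$ annuli around $z$. We use that restricting a partial colouring $\sigma$ to a subgraph can only enlarge $U(\sigma)$.

First take the outermost of these annuli, a seed that succeeds for $\omega_0$, and the corresponding graph $H$. Let $\mathcal E$ be the event that the holes of $\sigma_S$ in the inner ball have total cost at least $(x+1)\beta$. Restricting $\sigma_S$ to $H$ and applying Lemma~\ref{lem:extend} with $\omega(X)\le x\beta$, we get
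\[
\mu(\mathcal E)\,Z\le\exp(-(x+1)\beta)\,Z(H,\omega_0,\emptyset)\le\exp(-3\beta/4)\,Z.
\]

Next take any of the other $I-1$ annuli, a seed that succeeds for $\omega_1$ with $X\subseteq W$, and the corresponding graph $H$. Let $\mathcal E'$ be the event that $z$ is a hole of $\sigma_S$ and that this annulus contains no hole. On this event there is no hole in $P$, and restricting $\sigma_S$ to $H$ saves at least the cost $\beta$ of $z$. Since $\omega(X)\le\beta/2$, Lemma~\ref{lem:extend} gives
\[
\mu(\mathcal E')\,Z\le\exp(-\beta)\,Z(H,\omega_1,\emptyset)\le\exp(-\beta/4)\,Z.
\]

If $z$ is a hole and none of the $I-1$ events $\mathcal E'$ occurs, then each of the $I-1$ inner annuli contains a hole. These holes cost at least $(I-1)\beta/(2x)=(x+1)\beta$, so $\mathcal E$ occurs. This proves~\eqref{eq:hole}.

By~\eqref{eq:hole} and~\ref{G1}, the expected number under $\mu$ of holes of $\sigma_S$ outside $W$ is at most $\eta^KN/2+A_0NI\exp(-\beta/4)\le\eta^KN$. Hence $\dist(G\setminus W)\le\eta^KN$, as required.\qed

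\section{Proof of Lemma~\ref{lem:stuck}}\label{sec:stuck}

If stuck gadgets were common, then most of the partial colourings that contribute to $Z$ would admit very few of their good assignments. We group these colourings into few containers and show that no container can accommodate $S$.

\subsection{Containers for almost independent sets}
We need containers for sets that span a small proportion of a weighted hypergraph, with an error that tends to zero with this proportion, however small it is. The proof is a soft version of the hard-core algorithm of Campos and Samotij~\cite{CS}. For a function $\nu\ge0$ on the $\ell$-element subsets of a set, we write $\nu[U]=\sum_{E\subseteq U}\nu(E)$.

\begin{lemma}\label{lem:containers}
For all $\ell\ge1$ and $K_0\ge1$ there is a constant $A$ such that the following holds. Let $\nu\ge0$ be a function on the $\ell$-element subsets of a set $\Gamma$ of size $M$. Let $0<\eps<1$ and $1/M\le\tau\le\eps^2/A$, and suppose that
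\begin{equation}\label{eq:codeg}
\sum_{E\supseteq T}\nu(E)\le K_0\,\tau^{|T|-1}/M\qquad\text{for all non-empty }T\subseteq\Gamma.
\end{equation}
Then there is a family $\cC$ of at most $(M+1)^{A\tau M/\eps}$ subsets of $\Gamma$ such that
\begin{enumerate}[label=\upshape(\alph*)]
\item $\nu[C]\le\eps$ for every $C\in\cC$, and
\item for every $U\subseteq\Gamma$ there is $C\in\cC$ with $|U\setminus C|\le A\eps^{-1}\nu[U]^{1/\ell}M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=M\tau^{1-\ell}$, $b=2^\ell K_0$, $\vartheta=\eps/(16b)$, and $t=6\tau M/\vartheta$. Write $C_s$ for the $s$-random subset of a set $C$. For $T\subseteq C\subseteq\Gamma$ define
\[
Y_s(T,C)=(1-s)^{M-|C|}\,\EE\exp\big(-\lambda\nu[T\cup C_s]\big),\qquad\Phi(T,C)=\frac1\tau\int_0^\tau\log Y_s(T,C)\,ds.
\]
Equivalently, $Y_s(T,C)$ is the expectation of $\exp(-\lambda\nu[T\cup\Gamma_s])$ times the indicator of $\Gamma_s\subseteq C$. So $\Phi$ does not increase when $C$ shrinks. Considering the outcome $\Gamma_s=\emptyset$, we see that $-\lambda\nu[T]-2\tau M\le\Phi(T,C)\le0$.

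Given an input $U'\subseteq\Gamma$, start with $T=\emptyset$ and $C=\Gamma$. As long as some $f\in C\setminus T$ satisfies $\Phi(T+f,C)\le\Phi(T,C)-\vartheta$, query the first such $f$. Add it to $T$ if $f\in U'$, and remove it from $C$ otherwise. At the end,
\begin{equation}\label{eq:finger}
\vartheta|T|\le\lambda\nu[T]+2\tau M.
\end{equation}
The final set $C$ is determined by the final set $T$, since the input $T$ produces the same run. Let $\cC$ consist of the final sets $C$ of all runs with $|T|\le t$. Then $|\cC|\le(M+1)^t$.

To prove~(b), let $q=\min\{1,\tau\nu[U]^{-1/\ell}\}$ and run the algorithm on $U'=U_q$. Since $\EE\,\lambda\nu[U']\le\tau M$, we have $\lambda\nu[T]\le4\tau M$ with probability at least $3/4$, and then $|T|\le t$ by~\eqref{eq:finger}. If $q=1$, then no element of $U$ is removed from $C$. Otherwise each queried element of $U$ is added to $T$ with probability $q$, independently of the past. So the expected number of elements of $U$ that are queried while $|T|\le t$ is at most $(t+1)/q$. With probability at least $1/2$ this number is at most $4t/q=24\,\nu[U]^{1/\ell}M/\vartheta$. The two events occur together with positive probability, which gives~(b).

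To prove~(a), consider the final sets $T$ and $C$ of a run with $|T|\le t$, and put $C'=C\setminus T$. Let $y_s=\EE\exp(-\lambda\nu[T\cup C_s])$. Then
\[
\frac{d}{ds}\log y_s=-\frac1{1-s}\sum_{f\in C'}\Big(1-\frac{Y_s(T+f,C)}{Y_s(T,C)}\Big)\ge2\sum_{f\in C'}\log\frac{Y_s(T+f,C)}{Y_s(T,C)}.
\]
Integrating and using the stopping rule, we get $y_\tau\ge y_0\exp(-2\vartheta\tau M)$. Put $\Xi=\lambda\nu[C'_\tau]$. Since $\lambda\nu[T\cup C_\tau]\ge\lambda\nu[T]+\Xi$, it follows that
\begin{equation}\label{eq:lower}
\EE\exp(-\Xi)\ge\exp(-2\vartheta\tau M).
\end{equation}

We bound the left-hand side from above as in the proof of Janson's inequality. Given that a set $E$ lies in $C'_\tau$, the sets that meet $E$ contribute at most $b$ to the expectation of $\Xi$, by~\eqref{eq:codeg}. By Harris's inequality, for $\theta\ge0$,
\[
\EE\big[\exp(-\theta\Xi)\mid E\subseteq C'_\tau\big]\ge(1-\theta b)\,\EE\exp(-\theta\Xi).
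\]
Hence $-\frac d{d\theta}\log\EE\exp(-\theta\Xi)\ge(1-\theta b)\,\EE\Xi$. Integrating up to $\theta=1/b\le1$ gives $\EE\exp(-\Xi)\le\exp(-\EE\Xi/(2b))$. As $\EE\Xi=\tau M\nu[C']$, comparison with~\eqref{eq:lower} shows that $\nu[C']\le4b\vartheta=\eps/4$. Finally, the sets that meet $T$ have total weight at most $tK_0/M\le\eps/2$ if $A$ is large enough.
\end{proof}

\subsection{Counting gadgets}
Fix a typical graph $H$ and a pair $g$. Up to isomorphism there are $O(1)$ \emph{shapes} of gadgets. We fix a shape and count its embeddings at $g$ that are supported by $H$. The weight factorises over the copies, and we use the following bounds.
\begin{enumerate}[label=\upshape(W\arabic*)]
\item\label{W1} Given a designated edge of depth less than $h$, the embeddings of one copy attached to it have total weight $O(1)$.
\item\label{W2} Given a centre, the embeddings of one copy attached to it with $i\ge0$ prescribed leaves have total weight $O(p^i)$, and $O(pn^{-\kappa/m})$ if $i=1$.
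\item\label{W3} The embeddings of the chain from $g$ to a centre in a prescribed position have total weight $O(n^{-2})$.
\item\label{W4} If the centre is free to vary, then the embeddings of one copy attached to it with $i\ge1$ prescribed leaves have total weight $O(p^{i-1})$, and $O(p^{i-1}n^{-\kappa/m})$ if $i\ge2$.
\end{enumerate}
The first and third are~\ref{G2} and~\ref{G3}. In the other two the total weight is $O(n^{v-v(J)}p^{k-1})$, where $J$ is formed by the edges whose positions are given, so they follow from~\eqref{eq:ext}.

\begin{lemma}\label{lem:count}
The gadgets of a given shape at $g$ that are supported by $H$ and have $i$ prescribed pairs among their leaves have total weight $O(n^{-2})$ if $i=1$, and $O(n^{-2}p^{i-1}n^{-\kappa/m})$ if $i\ge2$.
\end{lemma}

\begin{proof}
There are $O(1)$ ways to decide which leaves of the shape are mapped to the prescribed pairs. Let $F^*$ be a copy in the shape that contains the largest number of these leaves. Using~\ref{W1} and~\ref{W2}, sum from the bottom up over all copies other than $F^*$ and those on the chain that leads to it. Then apply~\ref{W3} to the chain and~\ref{W4} to $F^*$. This gives $O(n^{-2}p^{i-1})$. If $i\ge2$, then either $F^*$ contains at least two prescribed leaves, or some other copy contains exactly one. In both cases we gain a factor $n^{-\kappa/m}$.
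\end{proof}

\subsection{Proof of Lemma~\ref{lem:stuck}}
Put $\eps=\eta^3$. As there are $O(1)$ shapes, it suffices to show that the stuck gadgets of each shape at $g$ that are supported by $H$ have total weight less than $2\eps$. Suppose that this fails for some shape with $\ell$ leaves. A gadget without leaves is never stuck, so $\ell\ge1$.

For $E\subseteq\Gamma$ let $\nu(E)$ be the total weight of those stuck gadgets for which $E$ is a good assignment. By Lemma~\ref{lem:count}, condition~\eqref{eq:codeg} holds with $K_0=O(1)$ and $\tau=pn^{-\kappa/(m\ell)}$. In particular, $\nu[\Gamma]\le K_0$. If $a$ is large, then Lemma~\ref{lem:containers} applies and yields a family $\cC$ with
\begin{equation}\label{eq:fewC}
\log|\cC|=O\big(\eta^{-3}n^{-\kappa/(m\ell)}N\log n\big).
\end{equation}

\begin{claim}\label{cl:dead}
There is a constant $b$, independent of $a$, such that for every $C\in\cC$
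\[
\PP(S\text{ is $C$-colourable})\le\exp(-\eta^bN).
\]
\end{claim}

\begin{proof}
Define lists by $\Lambda(f)=\{i\colon(f,i)\in C\}$. Since $\nu[C]\le\eps$, the gadgets that have no good assignment inside $C$ have total weight at least $\eps$. We shall find an $F$-tree $Y$ of bounded size and $\eps^{O(1)}n^{v(Y)}$ copies of $Y$ in $K_n$ that are not $C$-colourable.

If the gadgets that have a leaf with an empty list have total weight at least $\eps/2$, then by Lemma~\ref{lem:count} there are $\Omega(\eps n^2)$ pairs with an empty list. In this case we take $Y$ to be a single edge.

Otherwise, consider a gadget that has no good assignment inside $C$ and whose leaves have non-empty lists. Every copy attached to a centre has $k-1\ge2$ leaves. So we can choose colours from the lists such that the leaves of a copy all receive colour $i$ only if they all have the list $\{i\}$. This assignment is not good. Hence some centre carries $r-1$ copies whose leaves have the lists $\{i\}$ for $r-1$ different colours $i$.

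We call a centre with $r-1$ attached copies a \emph{star}. It has $u=2+(r-1)(v-2)$ vertices. By~\ref{W1}--\ref{W3}, the gadgets in which a given star of the shape is embedded in a given way have total weight $O(n^{-2}p^{(k-1)(r-1)})=O(n^{-u})$. After renaming the colours, we thus obtain a star and a set $\mathcal A\subseteq[n]^u$ of its embeddings, of density $\alpha=\Omega(\eps)$, in each of which the leaves of the $i$th copy have the list $\{i\}$ for $i=1,\dots,r-1$.

Next we construct a \emph{constellation} $Y$, as in~\cite{FKSS}. It consists of a base copy of $F$ and $r-1$ pendant copies, numbered $1,\dots,r-1$, at each edge of the base. We choose it together with a map $\psi$ from $V(Y)$ to the vertices of the star that sends the children in every copy numbered $i$ to leaves of the $i$th copy of the star.
\begin{itemize}
\item If $F$ is bipartite, map the base onto the centre, and attach to every base edge a copy of the whole star.
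\item If $F$ is collapsible, map the whole base to one endpoint $x_0$ of the centre. The $i$th copy of the star is attached along some edge $e_i$ of $F$. Collapsibility provides an edge $f_i$ and a homomorphism from $F-f_i$ to $F-e_i$ that sends both ends of $f_i$ to $x_0$. Attach the copies numbered $i$ along $f_i$.
\end{itemize}

Let $t=v(Y)$. For each of the $u$ vertices of the star choose $t$ independent random elements of $[n]$. Applying Jensen's inequality once in each coordinate, we see that all $t^u$ transversals lie in $\mathcal A$ with probability at least $\alpha^{t^u}$. Send each vertex $y$ of $Y$ to its own entry among the elements chosen for $\psi(y)$. The resulting map is uniformly random. With probability at least $\alpha^{t^u}-O(1/n)\ge\eps^{O(1)}$ it is injective and gives the list $\{i\}$ to all children in the copies numbered $i$, for every $i<r$. Such a copy of $Y$ is not $C$-colourable, since every edge of its base is forced to take colour $r$.

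In either case, the expected number of these copies of $Y$ in $S$ is at least $\eta^{O(1)}N$. By Fact~\ref{fact:pendant} we have $n^{v(Y)}p^{e(Y)}=\Theta(N)$, and $n^{v(Y')}p^{e(Y')}=\Omega(N)$ for all $Y'\subseteq Y$ with at least one edge. So $\bar\Delta=O(N)$, and the claim follows from Janson's inequality.
\end{proof}

Put $\xi=\eta^b$ and $y=\xi^2/4$. We take $a\ge2b+1$, and large enough that~\eqref{eq:eta} and~\eqref{eq:fewC} give $\log|\cC|\le\xi N/8$. Call a partial colouring $\sigma$ of $H$ \emph{poor} if $\nu[U(\sigma)]\le2K_0\varrho$. Let $\mathcal P$ be the event that $S$ is $U(\sigma)$-colourable for some poor $\sigma$. We estimate its probability in two ways.

Let $\mu$ be the distribution of $S$ reweighted by $w_{H,\omega,T}(S)/Z(H,\omega,T)$, and let $\sigma_S$ attain the maximum in $w_{H,\omega,T}(S)$. If $\nu(E)>0$, then $E$ is a good assignment of a stuck gadget, so
\[
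\mu\big(E\subseteq U(\sigma_S)\big)\le\frac{Z(H,\omega,T\cup E)}{Z(H,\omega,T)}<\varrho.
\]
By Markov's inequality, $\sigma_S$ is poor with $\mu$-probability at least $1/2$. Since $w_{H,\omega,T}\le1$, it follows that
\begin{equation}\label{eq:Plower}
\PP(\mathcal P)\ge\tfrac12Z(H,\omega,T)\ge\tfrac12\exp(-\eta^aN).
\end{equation}

On the other hand, by Lemma~\ref{lem:containers}(b), every poor $\sigma$ has a container $C\in\cC$ such that $U(\sigma)\setminus C$ involves at most $\varrho'n^2$ pairs, where $\varrho'=O(\eta^{-3}\varrho^{1/\ell})$. Suppose that $S$ is $U(\sigma)$-colourable. Then either $S$ contains more than $yN$ of these pairs, or $S$ becomes $C$-colourable after at most $yN$ edges are deleted.

For a given $\sigma$, the first possibility has probability at most
\[
(\mathrm e\varrho'/y)^{yN}\le\exp\big(-y\eta^{-a}N/(2\ell)\big)\le\exp\big(-N/(8\ell\eta)\big),
\]
and by~\ref{G1} there are at most $(r+1)^{A_0N}$ choices for $\sigma$. For a given $C$, the second possibility has probability at most $\exp(-\xi N/2)$, by Claim~\ref{cl:dead} and Fact~\ref{fact:del}. Therefore
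\[
\PP(\mathcal P)\le\exp(-N)+|\cC|\exp(-\xi N/2)\le\exp(-\xi N/4).
\]
Since $\eta^a\le\xi/8$ and $\xi N\to\infty$, this contradicts~\eqref{eq:Plower}.\qed

\section{Concluding remarks}

\subsection{The width of the window}
The exponent $\gamma$ that our proof gives is very small, while the lower bound on the relative width mentioned in the introduction is of order $(\ph n^2)^{-1/2}$. It is natural to guess that the lower bound is the truth. Deciding this, even for the triangle, seems to require a new idea.

\subsection{The location of the threshold}
Schacht and Schulenburg~\cite{SS} asked whether $\ph\,n^{1/m}$ converges (see also~\cite{FKSS,Co}). We do not answer this question, but Theorem~\ref{thm:main} reduces it to one that tolerates errors of size $o(N)$. Suppose that a constant $C$ lies strictly between the lower and the upper limit of $\ph\,n^{1/m}$. Then $\EE\dist(G(n,Cn^{-1/m}))/N$ tends to zero along one subsequence and is bounded away from zero along another. Hence the threshold constant exists as soon as this normalised expectation converges for every $C$.

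\subsection{More general graphs}
The assumption that $F$ is bipartite or collapsible was used only to pass from stars to constellations in Claim~\ref{cl:dead}. Theorem~\ref{thm:main} therefore holds for every strictly balanced graph for which this passage is possible with a polynomial loss. It is not possible in general (see~\cite{FKSS}). To treat a graph such as the Petersen graph, one would have to repair colourings in which a positive proportion of the pairs have forced colours.

\end{document}
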